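\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Chromatic and Fractional Chromatic Numbers\\ of Bounded-Degree Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{fractional chromatic number} $\chi_f$ of a graph is the least $q$ such that some random independent set contains each vertex with probability at least $1/q$. Lov\'asz showed in 1975 that an $n$-vertex graph can be coloured with $O(\chi_f\ln n)$ colours. We remove the dependence on $n$: a graph of maximum degree $\Delta$ can be coloured with $O(\chi_f\ln^3\Delta)$ colours, and this is tight apart from the power of the logarithm. When each vertex is to receive $b\gg\ln^3\Delta$ colours, $(1+o(1))b\chi_f$ colours are enough. This settles a problem of Dvo\v{r}\'ak, Sereni and Volec: there is an integer $t$ such that every triangle-free graph of maximum degree three has a $(14t:5t)$-colouring. The proof takes from cover-decomposition the method of repeated halving with small discrepancy, and supplies a halving step that works for independent sets.
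\end{abstract}

\section{Introduction}

To colour a graph is to cover its vertices by independent sets. Suppose that we are given a random independent set which contains each vertex with probability at least $1/3$. How many independent sets do we then need for a cover?

No constant is enough. The Kneser graph on the $r$-subsets of a $3r$-set, in which disjoint subsets are adjacent, meets the hypothesis: take all subsets containing a random point. Yet its chromatic number is $r+2$~\cite{Lov78}. In the positive direction, $O(\ln n)$ independent samples will cover a graph with $n$ vertices. But this says nothing when the graph is huge and sparse, since maximum degree $\Delta$ already guarantees a colouring with $\Delta+1$ colours.

The usual way to replace $n$ by $\Delta$ in such a bound is the Lov\'asz Local Lemma. It does not apply here, because the random set can be correlated at all distances. In fact no selection of samples need work. Consider the edgeless graph on the $r$-subsets of a $3r$-set, with the same random set as before. Any $2r$ samples leave a vertex uncovered. So the samples have to be cut up and recombined, and in a graph with good expansion the cuts are expensive. Our aim is to show that they can nevertheless be recombined with a loss that is only polylogarithmic in $\Delta$.

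\subsection{Terminology and Notation}

Graphs are finite, nonempty and simple unless we say otherwise. Throughout, $\Delta\ge3$ is an upper bound on the degrees, and $C$ denotes an absolute constant whose value may differ between statements.

The \emph{fractional chromatic number} $\chi_f(G)$ is the least $q$ for which some random independent set $\mathbf I$ has $\Pr[v\in\mathbf I]\ge1/q$ for every vertex $v$. By linear programming duality, it is also the least $q$ such that, for all nonnegative vertex weights, some independent set carries at least a $1/q$ fraction of the weight. The \emph{Hall ratio} $\rho(G)$ is the maximum of $|V(H)|/\alpha(H)$ over induced subgraphs $H$, where $\alpha$ is the independence number.

An \emph{$(a:b)$-colouring} gives each vertex $b$ colours out of $\{1,\dots,a\}$, so that adjacent vertices get disjoint sets. A graph is \emph{$(a:b)$-choosable} if such sets can be chosen whenever each vertex $v$ has its own list $L(v)$ of $a$ colours. The \emph{choice number} $\ch(G)$ is the least $a$ for which $G$ is $(a:1)$-choosable. Thus
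$$\rho(G)\le\chi_f(G)\le\chi(G)\le\ch(G).$$

A hypergraph has nonempty edges, which may be repeated. We write $\chi'_f(H)$ and $\ch'(H)$ for the fractional chromatic number and the choice number of its line graph.

\subsection{Results}

Our main result bounds the gap between fractional and integral colouring in terms of the degree alone.

\begin{theorem}\label{thm:main}
Every graph $G$ of maximum degree at most $\Delta$ satisfies $\chi(G)\le\ch(G)\le C\chi_f(G)\ln^3\Delta$.
\end{theorem}

\noindent The gap all but disappears when each vertex asks for polylogarithmically many colours.

\begin{theorem}\label{thm:fold}
Let $0<\eps\le1$ and $b\ge C\eps^{-8}\ln^3\Delta$. Every graph $G$ of maximum degree at most $\Delta$ is $(a:b)$-choosable for all $a\ge(1+\eps)b\chi_f(G)$.
\end{theorem}

\noindent Kneser graphs show that neither theorem holds with $o(\ln\Delta)$ in place of $\ln^3\Delta$ (Section~\ref{sec:lower}). We do not determine the best exponent.

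Dvo\v{r}\'ak, Sereni and Volec~\cite{DSV} proved that $\chi_f\le14/5$ for triangle-free graphs that are \emph{subcubic}, i.e.\ of maximum degree at most three. So each such graph has a $(14t:5t)$-colouring, with $t$ depending on the graph. They asked whether a single $t$ works for all of them. Theorem~\ref{thm:fold}, together with a fractional bound of Dvo\v{r}\'ak, Lidick\'y and Mohar~\cite{DLM}, answers this.

\begin{corollary}\label{cor:cubic}
There is a positive integer $t$ such that every subcubic triangle-free graph has a $(14t:5t)$-colouring.
\end{corollary}

Theorem~\ref{thm:main} also turns bounds on independent sets into bounds on colourings, with no dependence on the order of the graph.

\begin{corollary}\label{cor:hall}
Every graph $G$ of maximum degree at most $\Delta$ satisfies $\ch(G)\le C\rho(G)\ln^4\Delta$.
\end{corollary}

\noindent For example, Karger, Motwani and Sudan~\cite{KMS} showed for fixed $k\ge3$ that vector $k$-colourable graphs have $\rho=O(\Delta^{1-2/k}\sqrt{\ln\Delta})$, and deduced a bound on $\chi$ that is larger by a factor $O(\ln n)$. Corollary~\ref{cor:hall} gives $\chi=O(\Delta^{1-2/k}\ln^{9/2}\Delta)$, though without an efficient algorithm.

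Kahn~\cite{Kahn96} conjectured that $\ch'$ is asymptotic to $\chi'_f$ for hypergraphs of bounded edge size. We obtain this conclusion in the special case where the edges at each vertex are few in kind compared with the maximum degree.

\begin{corollary}\label{cor:hyper}
Let $H$ be a hypergraph with maximum degree $D$ and edges of size at most $k$, in which each vertex lies in at most $d$ distinct edges. If $D\to\infty$ and $kd\ln^3(kD)=o(D)$, then $\ch'(H)=(1+o(1))\chi'_f(H)$.
\end{corollary}

All of these statements come from one rounding theorem. It makes no assumption on the correlations within the random sets.

\begin{theorem}\label{thm:round}
Let $0<\eps\le1$, let $G$ have maximum degree at most $\Delta$, and let $(\mathbf I_\gamma)_{\gamma\in\Gamma}$ be a finite family of random independent sets of $G$. There are independent sets $I_\gamma\subseteq\{v:\Pr[v\in\mathbf I_\gamma]>0\}$ such that every vertex $v$ satisfies
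$$|\{\gamma:v\in I_\gamma\}|\ \ge\ (1-\eps)\sum_{\gamma\in\Gamma}\Pr[v\in\mathbf I_\gamma]-C\eps^{-7}\ln^3\Delta.$$
\end{theorem}

\noindent In Section~\ref{sec:round} we prove Theorem~\ref{thm:round} by repeated halving. One halving is the following discrepancy statement, which we prove in Section~\ref{sec:split}.

\begin{theorem}\label{thm:split}
Let $0<\eps\le1$. Let $G$ be a bipartite graph of maximum degree at most $\Delta$, with a finite list $L(v)$ at each vertex. There are sublists $L'(v)\subseteq L(v)$, disjoint for adjacent vertices, such that every vertex $v$ satisfies
$$|L'(v)|\ \ge\ (1-\eps)\frac{|L(v)|}{2}-C\eps^{-7}\ln^3\Delta.$$
\end{theorem}

\subsection{Related Work}

The method of Section~\ref{sec:round} is that of Bollob\'as, Pritchard, Rothvo\ss\ and Scott~\cite{BPRS}. They decompose a hypergraph into set covers by splitting it in two again and again, with small discrepancy at every vertex. The losses form a geometric series, so the final bound involves the maximum edge size and not the number of vertices. Rounding one binary digit at a time also appears in the work of Lov\'asz, Spencer and Vesztergombi~\cite{LSV}. In those settings a set is either kept or discarded. Here two sets have to be merged into one, and this calls for a different halving step.

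That step is modelled on the argument of Beck and Fiala~\cite{BF}, also used in~\cite{BPRS}, that an extreme solution has few fractional variables. We replace their dimension count by a spectral one. It uses the level-set argument behind Cheeger's inequality, and embeds a graph by its low eigenfunctions, as in multiway spectral partitioning~\cite{LOT}.

The closest predecessor of Theorem~\ref{thm:main} is Lov\'asz's bound $\chi\le(1+\ln\alpha)\chi_f$~\cite{Lov75}. The earlier bounds that we know in terms of $\chi_f$ and $\Delta$ alone go through the clique number, and are nearly linear in $\Delta$. Molloy's theorem~\cite{Mol} gives $O(\chi_f\Delta\ln\ln\Delta/\ln\Delta)$, and a recent preprint~\cite{OAI} gives $O(\Delta/\ln\Delta)$ for bounded clique number. Choice numbers of bipartite graphs have been studied in their own right since Alon and Krivelevich~\cite{AK} conjectured the bound $O(\ln\Delta)$; see Bradshaw, Mohar and Stacho~\cite{BMS}. Theorem~\ref{thm:split} is a statement of this kind, but what we need from it is the sharp fraction $1/2$. Any smaller constant would be useless after an unbounded number of halvings.

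The closest predecessor of Theorem~\ref{thm:fold} is due to Alon, Tuza and Voigt~\cite{ATV}, who showed that each graph is $(a:b)$-choosable for some $a,b$ with $a/b=\chi_f$. Their $b$ depends on the graph. Even without lists, attaining $\chi_f$ exactly can require $b$ exponential in the number of vertices~\cite{Fisher}.

For hypergraphs of bounded edge size, Kahn proved that $\ch'\sim\chi'_f$ when the codegrees are small~\cite{Kahn96} and when the edges have size two~\cite{Kahn00}; see the survey~\cite{KKKMO}. Qiao, Lu and Song~\cite{QLS} recently proved the related conjecture of Alon and Kim, which compares the chromatic index with the maximum degree.

\section{Rounding by Repeated Halving}\label{sec:round}

In this section we take Theorem~\ref{thm:split} as given. The plan is to represent each random set by a very long sequence of its values, and then to merge these in pairs until one is left. The length of the sequence depends on the graph. This does no harm, since the losses in the early rounds are tiny in proportion.

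\begin{proof}[Proof of Theorem~\ref{thm:round}]
A \emph{system of level $j$} consists of independent sets $I_{\gamma,i}\subseteq\{v:\Pr[v\in\mathbf I_\gamma]>0\}$, for $\gamma\in\Gamma$ and $1\le i\le2^j$. Its \emph{coverage} at $v$ is
$$c_j(v)=2^{-j}\,|\{(\gamma,i):v\in I_{\gamma,i}\}|.$$
Approximating the distribution of each $\mathbf I_\gamma$ by one with dyadic probabilities, we obtain for some $T$ a system of level $T$ with $c_T(v)\ge\sum_\gamma\Pr[v\in\mathbf I_\gamma]-1$ for all $v$.

Suppose that we have a system of level $j\ge1$. Form a bipartite graph with two vertices $v^+,v^-$ for each $v\in V(G)$, joining $u^+$ to $v^-$ if $u=v$ or $uv\in E(G)$. Its degrees are at most $\Delta+1$. Give it the lists
$$L(v^+)=\{(\gamma,i):v\in I_{\gamma,2i-1}\},\qquad L(v^-)=\{(\gamma,i):v\in I_{\gamma,2i}\},$$
where $1\le i\le2^{j-1}$. Apply Theorem~\ref{thm:split} with parameter $\eps_j=2^{-j/8}\eps/12$, and put
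$$I'_{\gamma,i}=\{v:(\gamma,i)\in L'(v^+)\cup L'(v^-)\}\ \subseteq\ I_{\gamma,2i-1}\cup I_{\gamma,2i}.$$
Two adjacent vertices cannot enter this set with the same sign, as the old sets are independent. They cannot enter it with opposite signs, as adjacent sublists are disjoint. So the new sets form a system of level $j-1$. Since $L'(v^+)$ and $L'(v^-)$ are disjoint too,
$$c_{j-1}(v)\ \ge\ (1-\eps_j)c_j(v)-4C\,2^{-j}\eps_j^{-7}\ln^3(\Delta+1).$$

Do this for $j=T,\dots,1$. As $\sum_{j\ge1}2^{-j/8}<12$, we have
$$\prod_{j\ge1}(1-\eps_j)\ge1-\eps
\qquad\text{and}\qquad
\sum_{j\ge1}2^{-j}\eps_j^{-7}=(12/\eps)^7\sum_{j\ge1}2^{-j/8}\le12^8\eps^{-7}.$$
Hence $c_0(v)\ge(1-\eps)c_T(v)-O(\eps^{-7}\ln^3\Delta)$, and the system of level $0$ is the required family.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:fold}]
Let $\mathbf I$ be a random independent set witnessing $\chi_f(G)$. Given lists of size $a\ge(1+\eps)b\chi_f(G)$, put $\mathbf I_\gamma=\{v\in\mathbf I:\gamma\in L(v)\}$ for each colour $\gamma$. Then $\sum_\gamma\Pr[v\in\mathbf I_\gamma]\ge(1+\eps)b$ for every $v$. Apply Theorem~\ref{thm:round} with parameter $\eps/4$, and give the colour $\gamma$ to the vertices of $I_\gamma$. Every vertex receives colours only from its own list, and their number is at least
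$$(1-\eps/4)(1+\eps)b-O(\eps^{-7}\ln^3\Delta)\ \ge\ b+\eps b/2-O(\eps^{-7}\ln^3\Delta).$$
This is at least $b$ if the constant in Theorem~\ref{thm:fold} is large enough. For Theorem~\ref{thm:main}, take $\eps=1$ and $b=\lceil C\ln^3\Delta\rceil$, and keep one colour at each vertex.
\end{proof}

\subsection{Subcubic Graphs: Proof of Corollary~\ref{cor:cubic}}

We use two known results.

\begin{fact}
Every subcubic triangle-free graph has $\chi_f\le14/5$~\cite{DSV}. With two exceptions, every connected subcubic triangle-free graph has $\chi_f\le11/4$~\cite{DLM}.
\end{fact}

Note that $14/5=(1+1/55)\cdot11/4$. So by Theorem~\ref{thm:fold} there is a $t_0$ such that, for all $t\ge t_0$, every connected subcubic triangle-free graph other than the two exceptions is $(14t:5t)$-colourable. The linear program defining $\chi_f$ has a rational optimal solution, so the exceptions have a $(14t_1:5t_1)$-colouring and a $(14t_2:5t_2)$-colouring respectively, for some $t_1,t_2$. An $(a:b)$-colouring yields a $(qa:qb)$-colouring by copying each colour $q$ times. Hence any multiple $t\ge t_0$ of $t_1t_2$ works for all connected graphs in the class. Components can be coloured separately, so it works for the whole class. \qed

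\subsection{The Hall Ratio: Proof of Corollary~\ref{cor:hall}}

By Theorem~\ref{thm:main} it is enough to show that $\chi_f(G)\le4\ell\rho(G)$, where $\ell=\lceil\log_2(2\Delta)\rceil+1$. This is a routine grouping of weights. Take vertex weights $w$ of total $1$, and ignore the vertices of weight zero. Delete every vertex that has a neighbour more than $2\Delta$ times as heavy. A vertex $u$ causes the deletion of weight at most $w(u)/2$, so weight at least $1/2$ survives.

Call $\lfloor\log_2w(v)\rfloor$ the \emph{level} of $v$. The levels of adjacent survivors differ by less than $\ell$. Some residue class of levels modulo $\ell$ has surviving weight at least $1/(2\ell)$, and within this class no edge joins survivors of different levels. From the survivors in each of its levels, take an independent set with at least a $1/\rho(G)$ fraction of the vertices, and hence at least a $1/(2\rho(G))$ fraction of the weight. The union is independent and has weight at least $1/(4\ell\rho(G))$. \qed

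\subsection{Hypergraphs: Proof of Corollary~\ref{cor:hyper}}

Let $G$ be the line graph of $H$, with the adjacencies between copies of the same edge removed. Its degrees are at most $kD$. Write $p_e$ for the multiplicity of an edge $e$.

There are two natural random independent sets in $G$. For the first, take a random matching witnessing $\chi'_f(H)$ and add all copies of its edges. A matching contains at most one copy of $e$, so this set contains $e$ with probability at least $p_e/\chi'_f(H)$. For the second, colour the distinct edges greedily with $kd$ colours, and take all copies of the edges in a random colour class.

Fix $0<\eps<1$. Let $\mathbf I$ be the first set with probability $1-\eps$ and the second with probability $\eps$. Given lists of size at least $(1-\eps)^{-2}\chi'_f(H)$, apply Theorem~\ref{thm:round} to the sets $\{e\in\mathbf I:\gamma\in L(e)\}$. Since $\chi'_f(H)\ge D$, each copy of $e$ receives at least
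$$p_e+\frac{\eps D}{kd}-C\eps^{-7}\ln^3(kD)$$
colours from its list, which is at least $p_e$ for large $D$. The $p_e$ copies can therefore pick distinct colours greedily, and the result is a proper edge-colouring. The inequality $\ch'(H)\ge\chi'_f(H)$ always holds. \qed

\subsection{Lower Bounds}\label{sec:lower}

We return to the Kneser graph of the introduction. It has $\chi_f\le3$ and degree $\binom{2r}{r}\le4^r$, while $\chi=r+2$ by Lov\'asz's theorem~\cite{Lov78}. With $r=\lfloor\log_4\Delta\rfloor$ this gives $\chi/\chi_f=\Omega(\ln\Delta)$. Moreover, an $(a:b)$-colouring contains a proper colouring with $a$ colours, so there is no $(6b:b)$-colouring when $b\le r/6$. Thus Theorem~\ref{thm:fold} requires $b=\Omega(\ln\Delta)$ even for $\eps=1$.

\section{Splitting Lists in Bipartite Graphs}\label{sec:split}

We begin with an informal account. Whenever two adjacent vertices share a colour, a real variable records which of them is winning it, and by how much. A vertex may keep a colour if it wins that colour against all of its neighbours. We count the colours won at each vertex by a smoothed step function, and maximize a smoothed minimum of these counts. If all the variables are zero, then every vertex scores about half of its list, although nothing has been decided.

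We then gradually raise the margin needed for a win. The optimum falls at a rate given by the number of undecided colours at a typical vertex. In the Beck--Fiala argument, many undecided variables would allow a move that preserves every constraint. Here they allow a move that preserves every score to first order and improves the objective to second order. So at an optimum there are few of them, and the optimum falls slowly.

The lemma that provides the move concerns the following objects. A \emph{network} is a finite bipartite multigraph without isolated vertices, in which each edge $e$ has a colour and a \emph{mass} $m_e>0$. A \emph{star} is the set of all edges of one colour at one vertex. Stars are indexed by the vertex and the colour, so every edge is in exactly two of them. We write $m(s)$ for the total mass of a set $s$ of edges. For a real function $\eta$ on the edges, put
$$\|\eta\|^2=\sum_em_e\eta_e^2,\qquad
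\En(\eta)=\sum_{\text{stars }s}\ \min_{c\in\mathbb R}\ \sum_{e\in s}m_e(\eta_e-c)^2.$$
Then $\En$ is a nonnegative quadratic form, and $\En(\eta)\le2\|\eta\|^2$. Call $\eta$ \emph{balanced} if $\sum_{e\ni v}m_e\eta_e=0$ at every vertex $v$.

\begin{lemma}\label{lem:count}
Let $0<\kappa\le1$. Suppose that each vertex $v$ of a network has a weight $w_v$ such that every star at $v$ has mass at most $w_v$. If $\En(\eta)\ge\kappa\|\eta\|^2$ for all balanced $\eta$, then
$$2\sum_em_e\le(200/\kappa)^3\sum_vw_v.$$
\end{lemma}

\noindent We postpone its proof to Section~\ref{sec:count}.

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Let $n=|V(G)|$, and set
$$\tau=\eps/8,\qquad\lambda=\frac{\ln\Delta}{\tau},\qquad\kappa=\frac\tau\lambda,\qquad K=(200/\kappa)^3=O(\eps^{-6}\ln^3\Delta).$$
Our smoothed step function is
$$\phi(x)=\frac1Z\int_{-\infty}^x\frac{\exp(\tau u)}{\cosh u}\,du,
\qquad\text{where}\quad
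Z=\int_{-\infty}^{\infty}\frac{\exp(\tau u)}{\cosh u}\,du=\int_{-\infty}^{\infty}\frac{\cosh(\tau u)}{\cosh u}\,du\ge\pi.$$
It increases from $\phi(-\infty)=0$ to $\phi(\infty)=1$, and
\begin{equation}\label{eq:phi}
0<\phi'(x)\le\exp(-|x|/2),\qquad\frac{\phi''(x)}{\phi'(x)}=\tau-\tanh x.
\end{equation}
For $u\ge0$, convexity gives $\sinh(\tau u)\le2\tau\sinh(u/2)\le\tau\exp(u/2)$. Hence
$$1-2\phi(0)=\frac2Z\int_0^\infty\frac{\sinh(\tau u)}{\cosh u}\,du\le\frac{8\tau}{\pi}\le4\tau.$$
Together with \eqref{eq:phi}, this yields
\begin{equation}\label{eq:values}
\phi(-\tau)\ge\tfrac12-3\tau,\qquad\phi(-2/\tau)\le2\exp(-1/\tau)\le\tau.
\end{equation}

Let $\sigma_v=1$ on one side of $G$ and $\sigma_v=-1$ on the other. A \emph{link} is an edge $uv$ of $G$ together with a colour $i\in L(u)\cap L(v)$. For $i\in L(v)$, the star $(v,i)$ consists of the links of colour $i$ at $v$; there are at most $\Delta$ of them. Each link $e$ has a variable $y_e\in[-\infty,\infty]$. The \emph{value} of the star $s=(v,i)$ is
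$$z_s=-\frac1\lambda\ln\sum_{e\in s}\exp(-\lambda\sigma_vy_e)\ \in[-\infty,\infty],$$
with the natural conventions at infinity. In particular an empty star has value $+\infty$. Note that
\begin{equation}\label{eq:min}
z_s\le\sigma_vy_e\quad\text{for all }e\in s.
\end{equation}
For a \emph{margin} $\theta\ge0$, define
$$A_v(\theta,y)=\sum_{i\in L(v)}\phi(z_{(v,i)}-\theta)-(\tfrac12-3\tau)|L(v)|,
\qquad
F(\theta,y)=-\frac1n\ln\sum_v\exp(-nA_v(\theta,y)).$$
Then $\min_vA_v-1\le F\le\min_vA_v$. For fixed $\theta$, the function $F$ is continuous in $y$, which ranges over a compact space. So it attains a maximum, which we call $M(\theta)$.

\begin{claim}\label{claim:slope}
If $\theta\ge0$ and $y$ maximizes $F(\theta,\cdot)$, then $\frac{\partial F}{\partial\theta}(\theta,y)\ge-K$.
\end{claim}

Let us first see how the claim implies the theorem. Since $\phi'$ and $\phi''$ are bounded, $|\partial^2F/\partial\theta^2|$ is bounded by a number $B$ that does not depend on $\theta$ or $y$. Evaluating $F(\theta+h,\cdot)$ at a maximizer for $\theta$ gives $M(\theta+h)\ge M(\theta)-Kh-Bh^2$ for $h>0$. Summing over finer and finer partitions of $[0,2/\tau]$, we get
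$$M(2/\tau)\ge M(0)-2K/\tau.$$
At $y=0$ every star has value at least $-(\ln\Delta)/\lambda=-\tau$. So $A_v(0,0)\ge0$ for all $v$ by \eqref{eq:values}, and $M(0)\ge-1$.

Now take a maximizer $y$ for $\theta=2/\tau$, so that $A_v\ge-1-2K/\tau$ for every $v$. Put
$$L'(v)=\{i\in L(v):z_{(v,i)}>0\}.$$
By \eqref{eq:min}, the two stars of a link cannot both have positive value, so adjacent sublists are disjoint. A colour of $L'(v)$ contributes at most $1$ to the sum in $A_v$, and by \eqref{eq:values} any other colour contributes at most $\tau$. Therefore
$$|L'(v)|\ge(\tfrac12-4\tau)|L(v)|-1-2K/\tau,$$
which is the bound in the theorem.

\medskip\noindent\emph{Proof of Claim~\ref{claim:slope}.}
Suppose that $y_e$ is finite and that one of the two stars of $e$ has finite value. Then so does the other. Indeed, by \eqref{eq:min} its value could otherwise only be $-\infty$. That value would be caused by a different link, and so would not depend on $y_e$. Then $F$ would be strictly monotone in $y_e$, contrary to maximality.

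Call a link \emph{floating} if its variable and the values of both its stars are finite. By the last paragraph, the stars of finite value are exactly those containing a floating link, and in such a star only the floating links contribute to the sum defining $z_s$. We fix all other variables, so that $F$ becomes a smooth function of the floating ones. From now on, only floating links and stars of finite value are considered. If there are none, then $\partial F/\partial\theta=0$ and we are done.

For a vertex $v$, a star $s$ at $v$ and a link $e\in s$, put
$$w_v=\frac{\exp(-nA_v)}{\sum_u\exp(-nA_u)},\qquad
\pi_s(e)=\frac{\exp(-\lambda\sigma_vy_e)}{\sum_{e'\in s}\exp(-\lambda\sigma_vy_{e'})}.$$
Write $\Ex_s$ and $\Var_s$ for the mean and variance under $\pi_s$. If $y$ moves in a direction $\eta$, the first two derivatives of $z_s$ are
\begin{equation}\label{eq:dz}
\dot z_s=\sigma_v\Ex_s\eta,\qquad\ddot z_s=-\lambda\Var_s\eta,
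\end{equation}
and those of $F$ are
\begin{equation}\label{eq:dF}
\dot F=\sum_vw_v\dot A_v,\qquad
\ddot F=\sum_vw_v\ddot A_v-n\Bigl(\sum_vw_v\dot A_v^2-\dot F^2\Bigr).
\end{equation}

Let $e$ be a link with stars $s$ at $u$ and $s'$ at $v$. Since $\sigma_u=-\sigma_v$, the condition $\partial F/\partial y_e=0$ says that
$$w_u\,\phi'(z_s-\theta)\,\pi_s(e)=w_v\,\phi'(z_{s'}-\theta)\,\pi_{s'}(e).$$
Call this positive number $m_e$. With these masses the floating links form a network, in which a star $s$ at $v$ has
$$m(s)=w_v\phi'(z_s-\theta)\le w_v\qquad\text{and}\qquad\pi_s(e)=m_e/m(s).$$
In particular $\En(\eta)=\sum_sm(s)\Var_s\eta$, and
\begin{equation}\label{eq:slope}
-\frac{\partial F}{\partial\theta}=\sum_sm(s)=2\sum_em_e.
\end{equation}

Let $\eta$ be balanced. By \eqref{eq:dz}, we have $w_v\dot A_v=\sigma_v\sum_{e\ni v}m_e\eta_e=0$ for every $v$. So the term involving $n$ in \eqref{eq:dF} vanishes. Writing $\psi_s=\tau-\tanh(z_s-\theta)$ and using \eqref{eq:phi} and \eqref{eq:dz}, we find that
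\begin{align*}
\ddot F&=\sum_sm(s)\bigl(\psi_s(\Ex_s\eta)^2-\lambda\Var_s\eta\bigr)\\
&=\sum_s\psi_s\sum_{e\in s}m_e\eta_e^2-\sum_s(\psi_s+\lambda)\,m(s)\Var_s\eta.
\end{align*}
The two stars $s,s'$ of a link satisfy $(z_s-\theta)+(z_{s'}-\theta)\le0$, by \eqref{eq:min}. As $\tanh$ is odd and increasing, it follows that $\psi_s+\psi_{s'}\ge2\tau$. Also $\psi_s\le2\le\lambda$. Since $y$ is a maximizer,
$$0\ge\ddot F\ge2\tau\|\eta\|^2-2\lambda\En(\eta).$$
Thus $\En(\eta)\ge\kappa\|\eta\|^2$ for all balanced $\eta$. The weights $w_v$ sum to at most $1$ over the network, so Lemma~\ref{lem:count} bounds the right side of \eqref{eq:slope} by $K$. This proves the claim, and with it the theorem.
\end{proof}

\subsection{Counting Floating Variables: Proof of Lemma~\ref{lem:count}}\label{sec:count}

A function that depends only on the colour of an edge has $\En=0$, but it need not be balanced. We will show that it is cheap to balance, except for one obstruction for each slowly varying function on the vertices. However, each slowly varying function can also be used separately on every colour. So it supplies many new functions with small $\En$, and these outweigh the obstructions. To make the comparison we first pass to a suitable set of vertices.

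Let $X$ be the vertex set, let $\mu_v=\sum_{e\ni v}m_e$, and put $\delta=\kappa/200$. For $S\subseteq X$ write $\mu(S)=\sum_{v\in S}\mu_v$, and similarly for other vertex weights. Let $m(S,S')$ be the mass of the edges between disjoint sets $S$ and $S'$. Suppose that the lemma fails, i.e.\ that $\mu(X)>\delta^{-3}w(X)$.

\paragraph{Choosing the vertices.}
Choose $W\subseteq X$ to maximize
$$\delta\mu(W)-\delta^{-2}w(W)-m(W,X\setminus W).$$
This quantity is positive for $X$ and zero for the empty set, so $W$ is nonempty. For $v\in W$, let $\beta_v$ be the mass of the edges from $v$ to $X\setminus W$. Comparing $W$ with $W\setminus S$ shows that
\begin{equation}\label{eq:cut}
\beta(S)+\delta^{-2}w(S)\le\delta\mu(S)+m(S,W\setminus S)\qquad\text{for all }S\subseteq W.
\end{equation}
Taking $S=\{v\}$ gives
\begin{equation}\label{eq:spread}
w_v\le2\delta^2\mu_v\qquad\text{for all }v\in W.
\end{equation}

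\paragraph{Slowly varying functions.}
Let $E_W$ be the set of edges with both ends in $W$. Write $e^+$ and $e^-$ for the ends of $e$ on the first and second side of the network. Functions on $W$ carry the inner product with weights $\mu_v$, whose norm we denote by $\|\cdot\|_\mu$. Functions on $E_W$ carry the inner product with weights $m_e$, and we extend them by zero to the other edges. Define $(\nabla f)_e=f(e^+)-f(e^-)$ for $e\in E_W$. The adjoint is
\begin{equation}\label{eq:adj}
(\nabla^*\xi)(v)=\pm\frac1{\mu_v}\sum_{e\ni v}m_e\xi_e,
\end{equation}
with the sign given by the side of $v$. So a function on $E_W$ that is orthogonal to the range of $\nabla$ is balanced.

Let $f_1,f_2,\dots$ be an orthonormal eigenbasis of $\nabla^*\nabla$, with eigenvalues $\nu_1\le\nu_2\le\dotsb$. Let $r$ be the number of eigenvalues that are at most $\delta^2$. Constant functions have eigenvalue zero, so $r\ge1$. For $f=f_j$ with $j\le r$, apply \eqref{eq:cut} to the sets $\{v:f(v)^2>x\}$ and integrate over $x\ge0$. By Cauchy--Schwarz,
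\begin{align*}
\sum_{v\in W}(\beta_v+\delta^{-2}w_v)f(v)^2
&\le\delta+\sum_{e\in E_W}m_e\,|f(e^+)^2-f(e^-)^2|\\
&\le\delta+\|\nabla f\|\cdot\sqrt2\,\|f\|_\mu\ \le\ 3\delta.
\end{align*}
Put $P_v=\sum_{j\le r}f_j(v)^2$ for $v\in W$, and $Q_e=\sum_{j\le r}(\nabla f_j)_e^2$ for $e\in E_W$. Summing over $j\le r$, we get
\begin{equation}\label{eq:sums}
\sum_{v\in W}\mu_vP_v=r,\qquad
\sum_{v\in W}\beta_vP_v\le3\delta r,\qquad
\sum_{v\in W}w_vP_v\le3\delta^3r,\qquad
\sum_{e\in E_W}m_eQ_e\le\delta^2r.
\end{equation}
If $e\in E_W$ has ends $u$ and $v$, in either order, then also
\begin{equation}\label{eq:ends}
P_u\le2P_v+2Q_e.
\end{equation}

\paragraph{A random function on the edges.}
For each colour $i$, let $h_i=\sum_{j\le r}g_{ij}f_j$, where the $g_{ij}$ are independent uniform signs. For $e\in E_W$ of colour $i$, put $\xi_e=h_i(e^+)$. Then $\Ex\,\xi_e^2=P_{e^+}$. By \eqref{eq:sums} and \eqref{eq:ends},
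$$r=\sum_{e\in E_W}m_e(P_{e^+}+P_{e^-})+\sum_{v\in W}\beta_vP_v\le3\,\Ex\|\xi\|^2+2\delta^2r+3\delta r.$$
Since $\delta\le1/200$, this gives
\begin{equation}\label{eq:norm}
\Ex\|\xi\|^2\ge r/4.
\end{equation}

To bound $\En(\xi)$, use the constant $c=h_i(v)$ for the star of colour $i$ at a vertex $v\in W$, and use $c=0$ for stars at other vertices. In expectation, an edge $e\in E_W$ then contributes $m_eQ_e$. An edge from $v\in W$ to $X\setminus W$ contributes $m_eP_v$, and the remaining edges contribute nothing. Hence
\begin{equation}\label{eq:energy}
\Ex\,\En(\xi)\le\delta^2r+3\delta r\le4\delta r.
\end{equation}

\paragraph{Balancing it.}
Let $\zeta$ be the orthogonal projection of $\xi$ onto the range of $\nabla$. This range has the orthonormal basis $q_j=\nabla f_j/\sqrt{\nu_j}$, taken over those $j$ with $\nu_j>0$. So $\|\zeta\|^2=\sum_j\langle\xi,q_j\rangle^2$. We treat the small and large eigenvalues separately.

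For the small ones, regard $\xi$ as a linear function of an arbitrary real array $(g_{ij})$. A star at $v$ has mass at most $w_v$, so \eqref{eq:spread} gives
$$\|\xi\|^2\le\sum_i\sum_{v\in W}w_vh_i(v)^2\le2\delta^2\sum_i\|h_i\|_\mu^2=2\delta^2\sum_{i,j}g_{ij}^2.$$
Thus, for a unit vector $q$, the coefficients of the linear form $g\mapsto\langle\xi,q\rangle$ have sum of squares at most $2\delta^2$. For random signs this means that $\Ex\langle\xi,q\rangle^2\le2\delta^2$. So the indices $j\le r$ contribute at most $2\delta^2r$ to $\Ex\|\zeta\|^2$.

For the large ones, we have
$$\sum_{j>r}\langle\xi,q_j\rangle^2=\sum_{j>r}\nu_j^{-1}\langle\nabla^*\xi,f_j\rangle_\mu^2\le\delta^{-2}\|\nabla^*\xi\|_\mu^2.$$
At a vertex $v\in W$, the contributions of different colours to $\sum_{e\ni v}m_e\xi_e$ are independent and have mean zero. Applying Cauchy--Schwarz within each star, and then \eqref{eq:ends}, we get
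$$\Ex\Bigl(\sum_{e\ni v}m_e\xi_e\Bigr)^2\le w_v\sum_{e\ni v}m_e\,\Ex\,\xi_e^2\le2w_v\mu_vP_v+2w_v\sum_{e\in E_W,\ e\ni v}m_eQ_e.$$
Divide by $\mu_v$ and sum over $v\in W$. By \eqref{eq:adj}, \eqref{eq:spread} and \eqref{eq:sums},
$$\Ex\|\nabla^*\xi\|_\mu^2\le2\sum_{v\in W}w_vP_v+8\delta^2\sum_{e\in E_W}m_eQ_e\le6\delta^3r+8\delta^4r.$$
Adding the two contributions gives
\begin{equation}\label{eq:corr}
\Ex\|\zeta\|^2\le6\delta r+10\delta^2r\le7\delta r.
\end{equation}

The function $\eta=\xi-\zeta$ is balanced for every choice of signs. By \eqref{eq:energy} and \eqref{eq:corr},
$$\Ex\,\En(\eta)\le2\,\Ex\,\En(\xi)+4\,\Ex\|\zeta\|^2\le36\delta r.$$
On the other hand $\|\eta\|^2=\|\xi\|^2-\|\zeta\|^2$, so by \eqref{eq:norm} and \eqref{eq:corr},
$$\kappa\,\Ex\|\eta\|^2\ge200\delta\,(\tfrac14-7\delta)\,r\ge43\delta r.$$
As $r\ge1$, some choice of signs has $\En(\eta)<\kappa\|\eta\|^2$. This contradicts the hypothesis of the lemma. \qed

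\section{Open Problems}

The largest value of $\chi/\chi_f$ among graphs of maximum degree $\Delta$ lies between $\Omega(\ln\Delta)$ and $O(\ln^3\Delta)$, and the main remaining question is its true order. We have not tried to optimize the dependence on $\eps$ in Theorem~\ref{thm:fold}. In particular, the integer $t$ that we obtain in Corollary~\ref{cor:cubic} is enormous, and we do not know whether $t=1$ works.

Our proof of Theorem~\ref{thm:split} takes a global maximum of a function that is not concave, although Claim~\ref{claim:slope} uses only local optimality. Can the sets in Theorem~\ref{thm:round} be found in polynomial time when the distributions are given explicitly?

\end{document}
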